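\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathscr C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sE}{\mathscr E}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sB}{\mathscr B}
\newcommand{\sS}{\mathscr S}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\db}{\overline\partial}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}
\title[The CR embedding theorem with parameters]{The CR embedding theorem with parameters\\ and stable Kodaira maps}
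\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact strictly pseudoconvex embeddable CR manifold of dimension at least three. A CR function on $X$ can disappear under arbitrarily small embeddable deformations. We show that the CR functions satisfying finitely many linear conditions extend to all nearby embeddable CR structures at once, with holomorphic dependence on the structure. No assumption is made on the Kohn--Rossi cohomology or on the Stein filling. As applications, we prove that $X$ has a stable embedding, that every smooth family of such manifolds has a smooth family of CR embeddings, and that the Kodaira maps of an elliptic Toeplitz operator become stable after a smoothing modification of finite rank.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Global CR functions connect the intrinsic geometry of a CR manifold with complex analysis. By a theorem of Boutet de Monvel \cite{Bou75}, a compact strictly pseudoconvex CR manifold of dimension at least five has enough of them to be embedded in some $\C^N$. In dimension three this holds exactly when $\db_b$ has closed range \cite{Koh86}. For deformation theory one needs to know whether the embedding can follow the CR structure when the latter varies. This stability problem is one of the motivations given by Herrmann, Hsiao, Marinescu and Shen \cite{HHMS} for their embeddings by high eigenfunctions of a Toeplitz operator. The model is the theorem of Kodaira, since the sections of a high power of a positive line bundle survive every small deformation. In this paper we prove that the CR embedding theorem holds with parameters, in all dimensions.

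The difficulty is that the space of CR functions can jump, so that the Szeg\H{o} projection is not continuous in the structure. Catlin and Lempert \cite{CL92} found embeddings which do not follow certain small embeddable deformations. The known positive results restrict the manifold or the deformation. In dimension at least five, Tanaka \cite{Tan75} proved stability in families where the first Kohn--Rossi cohomology has constant dimension, and Huang--Luk--Yau \cite{HLY06} treated families which depend in a CR way on a complex parameter; see also \cite{Lin73} and, for dimension three, \cite{LS19}. Following Burns--Epstein \cite{BE90}, Lempert \cite{Lem92,Lem94} proved that embeddings in $\C^2$ are stable. Further cases are due to Epstein \cite{Eps98} and Epstein--Henkin \cite{EH00}. Closest to our point of view is the theorem of Hsiao--Li--Marinescu \cite{HLM18}: in the presence of a transversal CR circle action, embeddings by high Fourier modes are stable under invariant deformations.

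We now state the results. Let $(X,T^{1,0}X)$ be a compact connected strictly pseudoconvex CR manifold of dimension $2n+1$, $n\geq1$, which is CR embeddable. Let $\xi$ be a contact form with positive Levi form and let $HX=\Ker\xi$. We denote by $\cH$ the Fr\'echet algebra of smooth CR functions. Orthogonality refers to the volume form defined by $\xi$.

By Gray's theorem, every CR structure near $T^{1,0}X$ has Levi distribution $HX$ after a small diffeomorphism. It is then described by an element $\mu$ of the Fr\'echet space
\[
\sE:=\cC^\infty\big(X,\operatorname{Hom}(T^{0,1}X,T^{1,0}X)\big).
\]
Its $(0,1)$-vectors are $\ol W+\mu\ol W$, $\ol W\in T^{0,1}X$, and its Cauchy--Riemann operator is
\[
\db_\mu u:=\db_bu+\mu\partial_bu,\qquad \mu\partial_bu:=du\circ\mu .
\]
Let $\sY$ be the set of $\mu\in\sE$ with $|\mu|<1$ for which there is a smooth embedding $F:X\to\C^N$, for some $N$, with $\db_\mu F=0$. Such a $\mu$ is automatically integrable and strictly pseudoconvex. For $n\geq2$ all integrable $\mu$ with $|\mu|<1$ belong to $\sY$. A map between open sets of Fr\'echet spaces is called holomorphic if it is continuous and holomorphic on complex lines.

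\begin{theorem}\label{thm:main}
Let $X$ be as above. There exist a neighborhood $\mathscr U$ of $0$ in $\sE$, a finite dimensional subspace $\cN\subset\cH$, and a holomorphic map
\[
\mathscr U\times\cH\to\cC^\infty(X),\qquad(\mu,f)\mapsto S_\mu f,
\]
which is linear in $f$ and has the following properties.
\begin{itemize}
\item[(i)] $\db_\mu S_\mu f=0$ for all $\mu\in\sY\cap\mathscr U$ and all $f\in\cH$.
\item[(ii)] $S_0f=f$ for all $f\in\cH\cap\cN^\perp$.
\item[(iii)] There is a CR embedding $F$ with components in $\cH\cap\cN^\perp$ such that $S_\mu F$ is a CR embedding of the structure $\mu$ for every $\mu\in\sY\cap\mathscr U$.
\end{itemize}
\end{theorem}

Thus a single holomorphic map embeds all nearby embeddable structures. By \cite{CL92} one cannot take $\cN=0$ in general. The set $\sY$ need not be a manifold, but $S_\mu$ is defined on a full neighborhood in $\sE$. Hence, if $\mu(t)\in\sY$ is continuous, smooth, real analytic or holomorphic in a parameter $t$, then so is $S_{\mu(t)}F$.

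A CR embedding $F$ of $X$ is called \emph{stable} if, for every sequence of embeddable CR structures converging to $T^{1,0}X$ in $\cC^\infty$, the structures far enough along the sequence have CR embeddings converging to $F$ in $\cC^\infty$.

\begin{corollary}\label{cor:stable}
Every compact connected strictly pseudoconvex embeddable CR manifold has a stable embedding. More precisely, every CR embedding with components in $\cH\cap\cN^\perp$ is stable.
\end{corollary}

The next application is global in the parameter. A \emph{smooth family} of compact strictly pseudoconvex CR manifolds consists of a proper submersion $\pi:\mathcal X\to M$ with connected fibers and a smooth subbundle of $\C\otimes\Ker d\pi$ which defines such a structure on each fiber.

\begin{theorem}\label{thm:families}
Let $\pi:\mathcal X\to M$ be a smooth family of compact strictly pseudoconvex CR manifolds of dimension $2n+1$. If $n=1$, assume that each fiber is embeddable. Then there is a smooth map
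\[
\mathcal X\to\C^N,\qquad N=(2n+2)(\dim M+1),
\]
whose restriction to every fiber is a CR embedding. Moreover, on each fiber the smooth CR functions in a subspace of finite codimension, depending only on that fiber, extend to smooth functions on $\mathcal X$ which are CR on all fibers.
\end{theorem}

Finally we return to the maps of \cite{HHMS}. Fix any volume form, with Szeg\H{o} projection $\Pi$. Let $P\in L^1_{\rm cl}(X)$ be formally self-adjoint with $\sigma_P(\xi)>0$. Let $f_j$ be orthonormal eigenfunctions of $T_P=\Pi P\Pi$ for the positive eigenvalues $\lambda_j$, and let $0\not\equiv\chi\in\cC^\infty_c((0,+\infty))$. By \cite[Theorem 1.4]{HHMS} the Kodaira map $G^P_k$, whose components are the finitely many nonzero functions $\chi(k^{-1}\lambda_j)f_j$, is a CR embedding for large $k$.

\begin{theorem}\label{thm:kodaira}
For every such $P$ there is a formally self-adjoint $\widetilde P\in L^1_{\rm cl}(X)$, with $\widetilde P-P$ smoothing and of finite rank, such that $G_k^{\widetilde P}$ is a stable CR embedding for every $\chi$ as above and all large $k$. Near $0\in\sE$ it extends to a holomorphic map $\mu\mapsto S_\mu G^{\widetilde P}_k$ which gives a CR embedding of each embeddable $\mu$.
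\end{theorem}

Several ideas in the proof come from earlier work. The operator $D(\mu)$ of Section \ref{sec:compact} is a version of the comparison of CR functions in \cite{BE90,Eps98}. Its rank is Epstein's relative index up to sign, and the boundedness of this index in dimension three is proved in \cite{Eps12}. We need a compactness statement as well, which we derive from the Bochner formula of Chanillo--Chiu--Yang \cite{CCY12} and the positivity theorem of Takeuchi \cite{Tak20}. The reduction to finite dimensions modulo displacements of $X$ in a complex manifold is the program of Kuranishi \cite{Kur77}, developed in \cite{Aka81,AGL02,Miy99} and, formally in dimension three, in \cite{BlE96}. We do not construct these displacements. We use them only as formal series and prove convergence for finitely many scalar coefficients, cf.\ Section \ref{sec:strategy}.

\section{Preliminaries}

\subsection{Notations}
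We use the Levi metric and the volume form of $\xi$, and $\mathcal T$ denotes the Reeb field. Scalar operators act on $\C^N$-valued functions componentwise, and a dot denotes the bilinear product of $\C^N$. If $Z\in\cH^N$ is a CR embedding, the kernel of $dZ:\C TX\to\C^N$ is $T^{0,1}X$.

Let $\Gamma^j$, with norm $\|\cdot\|_j$, be the Folland--Stein space \cite{FS74} of sections of a vector bundle having $j$ derivatives along $HX$ in $L^2$. The inclusion $\Gamma^{j+1}\subset\Gamma^j$ is compact, and $\Gamma^{2j}$ is contained in the Sobolev space of order $j$. We fix $s:=4n+4$. Then $\Gamma^{2n+2}\subset\cC^0$, $\Gamma^s\subset\cC^2$, and $\Gamma^{s-1}$, $\Gamma^s$ are algebras. We write $\cH^s$ for the space of CR functions in $\Gamma^s$; it contains $\cH$ as a dense subspace.

The manifold $X$ bounds a strictly pseudoconvex domain in a normal Stein space $V$ with finitely many singular points \cite{HL75,Ohs84}. We shrink $V$ so that this domain is Runge, and embed $V$ as a closed analytic subset of some $\C^{N_0}$. Let $z:X\to V_{\rm reg}$ be the inclusion. We use two classical facts.
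\begin{itemize}
\item[(X1)] The polynomials in $z$ are dense in $\cH$. (One extends to the domain, approximates by the bumping method, and applies the Oka--Weil theorem.)
\item[(X2)] Each $x\in X$ has a peak function $h\in\cH$, that is, $h(x)=1$ and $|h|<1$ elsewhere.
\end{itemize}

\begin{lemma}\label{lem:finitecodim}
If $\cN\subset\cH$ is finite dimensional, there is a CR embedding with components in $\cH\cap\cN^\perp$.
\end{lemma}
\begin{proof}
Let $h$ peak at $x$. The functions $h^j$ and $h^j(z-z(x))$ tend to $0$ in $L^2$, so their projections to $\cN$ tend to $0$ in $\cC^\infty$. For large $j$, their projections to $\cN^\perp$ therefore separate $x$ from a given other point and are immersive at $x$, respectively. We conclude by compactness.
\end{proof}

\subsection{The Heisenberg calculus}
From now on, an operator \emph{of order $m$} is a Heisenberg pseudodifferential operator of that order \cite{BG88,Pon08}. It maps $\Gamma^j$ to $\Gamma^{j-m}$, and its commutator with a smooth function has order $m-1$. The calculus is closed under composition and adjoints. Conjugation by a smooth family of contact diffeomorphisms gives a smooth family of operators of the same order.

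Let $\Pi$ be the Szeg\H{o} projection, $Q$ the orthogonal projection of $(0,1)$-forms onto $\Ker\db_b^*$, and $K$ the partial inverse of $\db_b$ on functions. Since $\db_b$ has closed range, $\Pi$ and $Q$ have order $0$ and $K$ has order $-1$ \cite[\S\S24--25]{BG88}. They satisfy
\begin{equation}\label{eq:hodge}
K\db_b=I-\Pi,\qquad \db_bK=I-Q,\qquad \Pi K=0,\qquad KQ=0 .
\end{equation}
If $a\in\cH^s$, then $Q(a\phi)=Q(aQ\phi)$. In particular $(a,\phi)\mapsto Q(a\phi)$ makes $\Ker K$ an $\cH$-module.

Let $C$ have order $-1$. By the Riesz theory of compact operators and the parametrix $\sum C^j$, there are a smoothing projection $p_C$ of finite rank and an operator $J_C$ of order $0$ such that
\begin{equation}\label{eq:riesz}
J_C(I-C)=(I-C)J_C=I-p_C,\qquad p_CJ_C=0 .
\end{equation}
Here $p_C$ is the spectral projection for the eigenvalue $1$. Both operators are norm limits of polynomials in $C$. So they preserve every $C$-invariant space of smooth sections which is relatively closed in $L^2$.

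\begin{lemma}\label{lem:comm}
If $A$ has order $0$, then $\|[A,b]\phi\|_s\leq C_A\|b\|_s\|\phi\|_{s-1}$ for scalar functions $b$, where $C_A$ is bounded by finitely many seminorms of $A$.
\end{lemma}
\begin{proof}
The statement is local. Let $X_i$ be vector fields spanning $HX$. We first note that $[A,b]X_i$ has $L^2$ operator norm $O(\|b\|_{\cC^2})$. Indeed, write $b(y)-b(x)=\sum\partial_jb(x)(y_j-x_j)+r(x,y)$. The sum contributes $\sum\partial_jb\,[A,x_j]X_i$, which is bounded. The kernel $A(x,y)r(x,y)$ and its $X_i$-derivative in $y$ are $O(d(x,y)^{-2n-1})$, where $d$ is the Carnot distance, and this is integrable.

Using a parametrix of the sub-Laplacian we write $X^IA=\sum_{|J|\leq s}A_JX^J$ for $|I|\leq s$, with $A_J$ of order $0$. By the Leibniz rule, $X^I[A,b]\phi$ equals $\sum_{|J|=s}[A_J,b]X^J\phi$ plus terms $A'(X^{J'}b\;X^{J''}A''\phi)$, where $A',A''$ have order $0$, $|J'|+|J''|\leq s$ and $|J''|\leq s-1$, and terms $bA_JX^J\phi$ with $|J|\le s-1$. The first sum has just been estimated. In each of the other products, one factor is in $\Gamma^{2n+2}\subset L^\infty$ and the other is in $L^2$.
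\end{proof}

We will apply the implicit function theorem in fixed spaces $\Gamma^j$, and we need smoothness of the solutions. Choose a smooth family of contact diffeomorphisms $\gamma_h$, $h\in\R^p$, with $\gamma_0=\mathrm{id}$, such that $h\mapsto\gamma_h(x)$ is a submersion at $0$ for every $x$. Lift it smoothly to the bundles under consideration, and let it act trivially on finite dimensional parameters. We call a holomorphic map $\Phi$ between open subsets of Folland--Stein spaces \emph{regular} if
$\Phi_h(u):=\gamma_h^*\Phi((\gamma_h^*)^{-1}u)$
is a smooth function of $(h,u)$ near $h=0$, for the same norms.

\begin{lemma}\label{lem:regular}
Heisenberg operators, products, and the bilinear maps of Lemma \ref{lem:comm} are regular. Regularity is preserved under composition and by the implicit function theorem. A regular map into $\Gamma^j$, $j\geq s-1$, restricts to a holomorphic map between the Fr\'echet spaces of smooth sections.
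\end{lemma}
\begin{proof}
The first claim follows from the invariance of the calculus, and the claim on compositions is clear. If $\Phi(u,y(u))=0$ and $\partial_y\Phi$ is invertible, then $y_h(u)$ is a continuous solution of $\Phi_h(u,y_h(u))=0$, hence a smooth one. Finally, for smooth $u$ the map $h\mapsto\gamma_h^*\Phi(u)=\Phi_h(\gamma_h^*u)\in\cC^0$ is smooth, and its derivatives are continuous in $u\in\cC^\infty$. By the submersion property $\Phi(u)$ is smooth and $\Phi$ is continuous in the $\cC^\infty$ topologies. The Cauchy formula gives holomorphy.
\end{proof}

\subsection{Three results from analytic geometry}
The first result is the extension of Kuhlmann's image theorem to Banach targets \cite{Mat00,BM23}.
\begin{itemize}
\item[(A1)] Let $g$ be a holomorphic map from a reduced finite dimensional complex space $Y$ to an open set $U$ of a Banach space. Suppose that $g$ is semi-proper: for each compact $U'\subset U$, the set $g(Y)\cap U'$ is covered by the image of a compact subset of $Y$. Then $g(Y)$ is locally an analytic subset of a finite dimensional complex submanifold of $U$.
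\end{itemize}
The second is a curve selection lemma.
\begin{itemize}
\item[(A2)] Let $g_1,\dots,g_l,r$ be holomorphic functions near $0$ in a Banach space $E$, and let $E_0\subset E$ be a dense subspace. If $r$ does not vanish identically on the germ $\{g_1=\dots=g_l=0\}$, then this germ contains a holomorphic arc through $0$, lying in a finite dimensional subspace of $E_0$, along which $r\not\equiv0$.
\end{itemize}
This follows from the local parametrization theorem \cite[Chapter II]{Ram70}. The germ has finitely many irreducible components. A component on which $r\not\equiv0$ is a finite branched cover of a neighborhood of $0$ in $E/E_1$, where $E_1$ is finite dimensional and can be taken in $E_0$. Take a branch over a line in $E_0/E_1$ on which the product of the values of $r$ on the fibers is not identically zero.

The third result is the Grauert--Hironaka division theorem \cite{Gra72,BiM87}. Order the monomials of $\C\{\zeta\}^l$, $\zeta\in\C^m$, by a positively weighted degree and then lexicographically. The smallest monomial of a series is its initial monomial.
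\begin{itemize}
\item[(A3)] Modulo given $g_1,\dots,g_r\in\C\{\zeta\}^l$, every convergent (resp.\ formal) series is congruent to a convergent (resp.\ formal) series containing no multiple of the initial monomials of the $g_j$. Every submodule has a system of generators, called a standard basis, for which this remainder is unique, also among formal series.
\end{itemize}
Note that a scalar holomorphic germ on a space of smooth sections is bounded on a ball of some norm $\|\cdot\|_j$. It therefore extends to a holomorphic germ on the completion for that norm.

\subsection{Strategy for the proof of Theorem \ref{thm:main}}\label{sec:strategy}
The CR functions of $\mu$ correspond to the kernel of an operator $D(\mu)$ on $\cH$, which is holomorphic in $\mu$ and has bounded rank on $\sY$. If $\sY$ were a finite dimensional analytic set, the Noetherian property would give $h_1,\dots,h_l\in\cH$ and holomorphic functions $c_i$ with
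\begin{equation}\label{eq:goal}
D(\mu)\Big(f-\sum_{i=1}^lc_i(\mu,f)h_i\Big)=0,\qquad \mu\in\sY,\ f\in\cH,
\end{equation}
and this is what we need. In Section \ref{sec:slices} we split $\sE=\sB\oplus\sS$, where $\sB$ consists of infinitesimally trivial deformations. We show that $\sY\cap(B\oplus\sS)$ is a finite dimensional analytic germ for each finite dimensional $B\subset\sB$, and that these germs detect the vanishing of holomorphic functions on $\sY$. Both facts rest on a compactness theorem proved in Section \ref{sec:compact}. In Section \ref{sec:proof} we trivialize the directions in $\sB$ by formal complex contact transformations and obtain a canonical formal solution of \eqref{eq:goal}. It converges for each $B$ by division, and then on an open set by the Baire theorem.

\section{The obstruction operator and a compactness theorem}\label{sec:compact}

\subsection{The operator $D(\mu)$}
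For $\mu$ small in $\Gamma^{s-1}$, the operator
\[
U_\mu:=\Pi+K\db_\mu=I+K\mu\partial_b
\]
is invertible on $\Gamma^s$ and on $\Gamma^1$. We put
\[
D(\mu):=\db_\mu U_\mu^{-1}\big|_{\cH^s},\qquad Q_\mu:=I-\db_\mu U_\mu^{-1}K .
\]
By \eqref{eq:hodge} we have $\Pi U_\mu^{-1}=\Pi$ and $K\db_\mu U_\mu^{-1}=I-\Pi$. Hence $D(\mu)$ takes values in $\Ker K$, the operator $Q_\mu$ is a projection onto $\Ker K$, and
\begin{equation}\label{eq:QD}
Q_\mu\db_\mu=D(\mu)\Pi .
\end{equation}
As $\mu\to0$, $U_\mu\to I$ in norm on $\Gamma^s$ and $Q_\mu\to Q$ in norm on $L^2$. By Lemma \ref{lem:regular}, $(\mu,f)\mapsto U_\mu^{-1}f$ is holomorphic on smooth sections. If $D(\mu)Z=0$, with $\mu\in\sE$ small and $Z\in\cH^N$ near a fixed CR embedding, then $U_\mu^{-1}Z$ is an embedding annihilated by $\db_\mu$, so $\mu\in\sY$.

For $f,g\in\cH^s$ put $f*_\mu g:=\Pi(U_\mu^{-1}f\;U_\mu^{-1}g)$. From \eqref{eq:QD} we get the Leibniz rule
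\begin{equation}\label{eq:leibniz}
D(\mu)(f*_\mu g)=Q_\mu\big((U_\mu^{-1}f)\,D(\mu)g+(U_\mu^{-1}g)\,D(\mu)f\big).
\end{equation}

\begin{lemma}\label{lem:rank}
There are $C>0$, an integer $q$, and a map $\lambda$ from $(0,1)$-forms to $\C^q$, given by inner products with smooth forms, such that for all $\mu\in\sY$ near $0$,
\[
\|\phi\|_1\leq C\|\phi\|_0\leq C^2|\lambda\phi|,\qquad \phi\in D(\mu)\cH^s .
\]
In particular $D(\mu)$ has rank at most $q$ and the same kernel as $\lambda D(\mu)$.
\end{lemma}
\begin{proof}
Let $\phi=\db_\mu u$ with $u\in\Gamma^s$ and $\db_b^*\phi=0$. For $n\geq2$ condition $Y(1)$ holds, and the maximal estimate gives $\|\phi\|_1\leq C(\|\db_b\phi\|_0+\|\phi\|_0)$. Since $\mu$ is integrable, $\phi$ is closed in the Cauchy--Riemann complex of $\mu$. Thus $\|\db_b\phi\|_0\leq C\|\mu\|_{\cC^1}\|\phi\|_1$, which can be absorbed.

For $n=1$ we use the Tanaka--Webster connection of $(\mu,\xi)$, in a unitary frame. The integrated Bochner formula of \cite{CCY12} reads
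\[
2\|u_{\bar11}\|^2=\|u_{\bar1\bar1}\|^2+(\mathsf P_\mu u\,|\,u)+\int_X\mathsf R_\mu|u_{\bar1}|^2 ,
\]
where $\mathsf R_\mu$ is the Webster curvature and $\mathsf P_\mu$ is the suitably normalized CR Paneitz operator. By \cite{Tak20}, $\mathsf P_\mu\geq0$ because $\mu$ is embeddable. Hence $\|\phi\|_1\leq C(\|u_{\bar11}\|+\|\phi\|_0)$ uniformly for $\mu$ near $0$, first for smooth $u$ and then by density. Since $\db_b^*\phi=0$, we have $\|u_{\bar11}\|\leq C\|\mu\|_{\cC^0}\|\phi\|_1+C\|\phi\|_0$, and we absorb again.

This proves the first inequality. The second follows from it and the compactness of $\Gamma^1\subset L^2$.
\end{proof}

\subsection{Limits of the kernels}
We measure the distance between closed subspaces of the Hilbert space $\cH^s$ by the norm of the difference of their orthogonal projections. An ideal $\fc\subset\cH$ is called \emph{large} if it is closed, has finite codimension, and has no common zero on $X$.

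\begin{theorem}\label{thm:compact}
Let $\mu_k\to0$ in $\sY$. Along a subsequence, $\Ker D(\mu_k)$ converges to a closed subspace $A\subset\cH^s$ of codimension at most $q$ which contains a large ideal.
\end{theorem}
\begin{proof}
We write $D_k,U_k,Q_k,*_k$ for the objects attached to $\mu_k$. By Lemma \ref{lem:rank} we may assume that the ranges $\Phi_k$ of $D_k$ have a fixed dimension $\delta\leq q$, and that they have orthonormal bases converging in $L^2$ to a basis of a space $\Phi\subset\Ker K$.

\emph{Step 1: The annihilator of $\Phi$ in $\cH$ has no common zero.}
Let $L\subset\cH$ have dimension $\delta+1$. Choose unit vectors $a_k\in L\cap\Ker D_k$, and let $a$ be a limit point. By \eqref{eq:leibniz} we have $Q_k((U_k^{-1}a_k)\Phi_k)\subset\Phi_k$, hence $Q(a\Phi)\subset\Phi$. So the subspace $\{a\in\cH:Q(a\Phi)\subset\Phi\}$ meets every such $L$ nontrivially, and has codimension at most $\delta$. Consequently the $\cH$-submodule $\Psi$ of $\Ker K$ generated by $\Phi$ is finite dimensional.

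Let $h$ peak at $x$. Since $Q(h^j\phi)\to0$ in $L^2$ for each $\phi$, the number $1$ is not an eigenvalue of $h$ on $\Psi$. If $p$ is the characteristic polynomial, then $p(h)$ annihilates $\Psi$ and does not vanish at $x$.

\emph{Step 2: If $a\in\cH$ annihilates $\Phi$ and $b=a^{2^\delta}$, then the distance from $bf_k$ to $\Ker D_k$ tends to $0$ for every bounded sequence $f_k$ in $\cH^s$.}
Let $\sigma_{1,k}\geq\dots\geq\sigma_{\delta,k}>\sigma_{\delta+1,k}=0$ be the singular values of $D_k:\cH^s\to L^2$. We prove by induction on $j\leq\delta$ that for every bounded sequence $f_k$ there are $g_k\in\cH^s$ with
\begin{equation}\label{eq:induction}
\|g_k-a^{2^j}f_k\|_s\to0,\qquad \|D_kg_k\|_0=O(\sigma_{j+1,k}).
\end{equation}
For $j=0$ take $g_k=af_k$. Suppose that \eqref{eq:induction} holds for some $j<\delta$, and let $g'_k$ be the functions corresponding to the constant sequence $1$. Since $Q(a\Phi)=0$, we have
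\[
\|Q(af\phi)\|_0\leq\|f\|_{\cC^0}\|Q(a\phi)\|_0=o(1)\|f\|_{\cC^0}\|\phi\|_0,\qquad f\in\cH^s,\ \phi\in\Phi_k .
\]
Therefore \eqref{eq:leibniz} gives
\[
g_k*_kg'_k=a^{2^{j+1}}f_k+o(1),\qquad \|D_k(g_k*_kg'_k)\|_0=o(\sigma_{j+1,k}).
\]
The component of $g_k*_kg'_k$ along the first $j+1$ singular vectors thus tends to $0$. Removing it gives \eqref{eq:induction} for $j+1$. The case $j=\delta$ is the claim.

\emph{Step 3.} Choose finitely many functions $b_i$ as in Step 2 without common zero, and put $c_i=\ol b_i/\sum|b_j|^2$. The operator
\[
f\mapsto\sum b_i\Pi(c_if)=f+\sum[b_i,\Pi](c_if)
\]
is a compact perturbation of the identity of $\cH^s$. Hence $\fc^s:=\sum b_i\cH^s$ is closed and has finite codimension, and $\fc^s\cap\cH$ is a large ideal. By Step 2 and the open mapping theorem, the distance to $\Ker D_k$ tends to $0$ uniformly on the unit ball of $\fc^s$. So the unit vectors of $(\Ker D_k)^\perp$ approach the finite dimensional space $(\fc^s)^\perp$. A subsequence of $\Ker D_k$ therefore converges, and its limit contains $\fc^s$.
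\end{proof}

\begin{lemma}\label{lem:adapted}
For each large ideal $\fc$ there is a CR embedding $Z_0\in\fc^N$ such that:
\begin{itemize}
\item[(a)] $\fc\cap\C[Z_0]$ is dense in $\fc$;
\item[(b)] there are finitely many entire functions vanishing on $Z_0(X)$ whose differentials at $Z_0(x)$ have common kernel $dZ_0(\C T_xX)$, for every $x\in X$.
\end{itemize}
We call such an embedding \emph{adapted} to $\fc$.
\end{lemma}
\begin{proof}
Let $\mathfrak j$ be the ideal of polynomials on $\C^{N_0}$ whose restrictions lie in $\fc$. It has finite codimension. By (X1) its restriction is dense in $\fc$, so it has no common zero on $X$. By the Artin--Tate lemma, the algebra $\C+\mathfrak j$ is generated by finitely many elements of $\mathfrak j$. They define a finite polynomial map $\Theta:\C^{N_0}\to\C^N$. Put $Z_0=\Theta\circ z$; then (a) holds.

Let $x\in X$ and choose $p\in\mathfrak j$ with $p(x)\neq0$. The formula $z_i=(pz_i)/p$ shows that $\Theta$ is immersive at $x$ and takes the value $\Theta(x)$ nowhere else. So $Z_0$ is an embedding, and $\Theta(V)$ is a closed analytic set which is smooth of dimension $n+1$ along $Z_0(X)$. Cartan's Theorem A gives (b).
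\end{proof}

\section{Reduction to finite dimensions}\label{sec:slices}

\subsection{The linearized equation}
For $\rho\in\cC^\infty(X,\C)$ let $v_\rho$ be the complex contact vector field with $\xi(v_\rho)=\rho$. For a section $\ol W$ of $T^{0,1}X$, the bracket $[\ol W,v_\rho]$ lies in $\C HX$, and we denote its $(1,0)$-part by $(\cP\rho)\ol W$. This defines an operator $\cP:\cC^\infty(X)\to\sE$ of order $2$. For CR functions $Z$ we have
\begin{equation}\label{eq:trivial}
\db_b(v_\rho Z)=(\cP\rho)\partial_bZ .
\end{equation}
Fix a CR embedding $Z_0\in\cH^N$ and a smooth map $\omega:X\to\C^N$ with $\omega\cdot dZ_0=\xi$. The derivative of $\mu\mapsto D(\mu)Z_0$ at $0$ is
\[
\ell\nu:=Q(\nu\partial_bZ_0),\qquad\nu\in\sE,
\]
and $\ell\cP=0$ by \eqref{eq:trivial}.

\begin{lemma}\label{lem:parametrix}
There are operators $\Lambda$ of order $-2$ and $C$ of order $-1$, and an operator $\cR(\cdot,\cdot)$ of order $0$ in the first argument and $1$ in the second, such that
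\begin{equation}\label{eq:parametrix}
\nu=\cP\Lambda\nu+\cR(\ell\nu,\omega\cdot\ell\nu)+C\nu,\qquad\nu\in\sE .
\end{equation}
\end{lemma}
\begin{proof}
Put $\eta=\nu\partial_bZ_0$ and $\theta=\ell\nu$, so that $\eta=\db_bK\eta+\theta$. Since $\omega\cdot\eta=0$, the function
\[
\rho=\Lambda\nu:=\omega\cdot K\eta=\sum_j[\omega_j,K]\eta_j
\]
is given by an operator of order $-2$. Then $u:=K\eta-v_\rho Z_0$ is given by an operator of order $-1$, and
\[
\omega\cdot u=0,\qquad \db_bu=(\nu-\cP\rho)\partial_bZ_0-\theta .
\]
Let $\ol W,\ol W'$ be local sections of $T^{0,1}X$. Applying $\ol W$ to the first equation and using the second, we find $(\ol W\omega)\cdot u=\omega\cdot\theta(\ol W)$. We now apply $\ol W'$. Since $d\xi=\sum d\omega_j\wedge dZ_{0,j}$, we have $(\ol W\omega)\cdot YZ_0=d\xi(\ol W,Y)$ for $Y\in T^{1,0}X$. Thus
\[
d\xi\big(\ol W,(\nu-\cP\rho)\ol W'\big)=\ol W'\big(\omega\cdot\theta(\ol W)\big)+(\ol W\omega)\cdot\theta(\ol W')-(\ol W'\ol W\omega)\cdot u .
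\]
The Levi form is nondegenerate, so a partition of unity gives \eqref{eq:parametrix}.
\end{proof}

We first apply the lemma to the embedding $z$. On $\Ker\ell$ we have $I-C=\cP\Lambda$, so this space is $C$-invariant. With the notation \eqref{eq:riesz}, put
\[
\sB:=(I-p_C)\Ker\ell,\qquad \beta:=(I-p_C)\cP\Lambda J_C,\qquad \sS:=\Ker\beta .
\]
Then $\cP\Lambda J_C=I$ on $\sB$, and $\beta$ is a projection of order $0$ onto $\sB$. Since $\sB$ has finite codimension in $\Ker\ell\supset\cP\cC^\infty(X)$, the operator $(I-\beta)\cP$ has finite rank, and is therefore smoothing. The splitting $\sE=\sB\oplus\sS$ is fixed from now on. For $e\in\sB$ we write $v(e):=v_{\Lambda J_Ce}$.

\subsection{Local charts}
In \eqref{eq:parametrix} the component $\omega\cdot\ell\nu$ is differentiated once more than the others. The main point of the next proof is that the nonlinear equation has a component with the same gain of regularity.

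\begin{theorem}\label{thm:chart}
Let $L\subset\cH$ be finite dimensional and let $Z_0\in L^N$ be a CR embedding. There are a finite rank projection $p$ of $\sE$ with $p\beta=\beta p=0$, and a holomorphic map $(w,Z)\mapsto\mu(w,Z)\in\sE$ defined near $(0,Z_0)$ in $(\sB\oplus p\sE)\times L^N$, with the following properties.
\begin{itemize}
\item[(i)] $\mu(0,Z_0)=0$ and $(\beta+p)\mu(w,Z)=w$.
\item[(ii)] Each solution $(\mu,Z)\in\sE\times L^N$ of $D(\mu)Z=0$ near $(0,Z_0)$ satisfies $\mu=\mu((\beta+p)\mu,Z)$. The same holds for formal arcs of solutions through $(0,Z_0)$.
\item[(iii)] Suppose that $Z_0$ is adapted to a large ideal, and put $\psi(w,Z):=D(\mu(w,Z))Z$. There is a continuous linear map $\lambda'$ of finite rank such that, along any holomorphic arc through $(0,Z_0)$, the equation $\lambda'\psi\equiv0$ implies $\psi\equiv0$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of {\rm(i)} and {\rm(ii)}]
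For $(\mu,Z)$ near $(0,Z_0)$ in $\Gamma^{s-1}\times L^N$, put $F=U_\mu^{-1}Z$ and $\eta=\mu\partial_bF\in\Gamma^{s-1}$. Then $F=Z-K\eta$ and $D(\mu)Z=Q\eta$. Choose a smooth bundle map $\kappa$ with $(\kappa\alpha)\cdot\partial_bZ_0=\alpha$ for all $\alpha\in(T^{1,0}X)^*$. We look for $b=\omega+\kappa\alpha$ such that
\begin{equation}\label{eq:b}
b\cdot\partial_bZ+\sum_j[\partial_bK,b_j]\eta_j=0 .
\end{equation}
By Lemma \ref{lem:comm} this is an affine equation for $\alpha$ in $\Gamma^s$, which reduces to $\alpha=0$ at $(0,Z_0)$. So it has a solution $b\in\Gamma^s$, holomorphic in $(\mu,Z)$. Equation \eqref{eq:b} says that $b\cdot\partial_bF=-\partial_bK(b\cdot\eta)$. Applying $\mu$ gives $(I+\mu\partial_bK)(b\cdot\eta)=0$, hence $b\cdot\eta=0$. Therefore
\[
b\cdot D(\mu)Z=\sum_j[b_j,Q]\eta_j\in\Gamma^s .
\]
We have obtained a regular holomorphic map
\[
\Xi(\mu,Z):=\big(D(\mu)Z,\ b\cdot D(\mu)Z\big)\in\Gamma^{s-1}\oplus\Gamma^s ,
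\]
whose derivative in $\mu$ at $(0,Z_0)$ is $\Xi'\nu=(\ell\nu,\omega\cdot\ell\nu)$.

Apply Lemma \ref{lem:parametrix} to $Z_0$. Since $\ell\beta=0$, we get $(I-\beta)\cR\,\Xi'=I-\beta-C_1$, where
\[
C_1:=(I-\beta)(\cP\Lambda+C)(I-\beta)
\]
has order $-1$. Put $p=p_{C_1}$ and $\cR_1=J_{C_1}(I-\beta)\cR$. Then $p\beta=\beta p=0$ and
\begin{equation}\label{eq:R1}
\cR_1\Xi'=I-\beta-p,\qquad(\beta+p)\cR_1=0 .
\end{equation}
The left side of the equation
\[
(\beta+p)\mu+\cR_1\Xi(\mu,Z)=w
\]
maps into $\Gamma^{s-1}$, and its derivative in $\mu$ at $(0,Z_0)$ is the identity. We define $\mu(w,Z)$ by the implicit function theorem. It is holomorphic with values in $\sE$ by Lemma \ref{lem:regular}. By \eqref{eq:R1} it satisfies (i) and $\cR_1\Xi=0$. Since $D(\mu)Z=0$ implies $\Xi=0$, local and formal uniqueness give (ii).
\end{proof}

For (iii) we need to know that the obstructions to deforming $Z_0$ form a finite dimensional space, also when $n=1$.

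\begin{lemma}\label{lem:obstruction}
Let $Z_0$ be adapted to a large ideal $\fc$. There is a vector space $\mathscr Z$ of smooth $\C^N$-valued $(0,1)$-forms, containing $\ell\sE$ with finite codimension, with the following property. If $\mu(t)$ and $F(t)$ are formal series with smooth coefficients such that
\[
\mu(0)=0,\qquad F(0)=Z_0,\qquad\db_{\mu}F=t^k\theta+O(t^{k+1}),\qquad Q\theta=\theta,
\]
where $k\geq1$, then $\theta\in\mathscr Z$.
\end{lemma}
\begin{proof}
Let $d=\dim\cH/\fc$. Choose finitely many $a\in\fc\cap\C[Z_0]$ without common zero, and let $\varphi$ run through the entire functions of Lemma \ref{lem:adapted}(b). Let $\mathsf M$ be the matrix of CR functions with rows $a^d\varphi'(Z_0)$. Its kernel at $x$ is $dZ_0(\C T_xX)$. We put
\[
\mathscr Z:=\{\theta:\ Q\theta=\theta,\ Q(\mathsf M\theta)=0\}\supset\ell\sE .
\]

We first prove that the codimension is finite. Choose a smooth matrix $\mathsf M'$ with $\mathsf M\mathsf M'\mathsf M=\mathsf M$. For $\theta\in\mathscr Z$, the form $\theta_1=\theta-\mathsf M'\mathsf M\theta$ has values in $\Ker\mathsf M$. Thus $\theta_1=\alpha\otimes\mathcal TZ_0+\nu\partial_bZ_0$ for a scalar $(0,1)$-form $\alpha$ and some $\nu\in\sE$. Let $W$ be the section of $T^{1,0}X$ with $\xi([\ol W',W])=\alpha(\ol W')$ for all sections $\ol W'$ of $T^{0,1}X$. Then $\theta_1-\db_b(WZ_0)=\nu'\partial_bZ_0$ for some $\nu'\in\sE$. Applying $Q$ we get
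\[
(I-C_2)\theta=\ell\nu',\qquad C_2:=[Q,\mathsf M']\mathsf M .
\]
So $C_2$, which has order $-1$, preserves $\mathscr Z$. By \eqref{eq:riesz} we have $(I-p_{C_2})\mathscr Z\subset\ell\sE$, as required.

Now let $\mu(t)$, $F(t)$ be given. With $f(t)$ running through the formal series of smooth functions, put
\[
A_j:=\{f(0):\db_\mu f=O(t^j)\},\qquad
\Omega_j:=\{\phi:\db_\mu f=t^j\phi+O(t^{j+1})\text{ for some }f\}.
\]
Then $\cH=A_1\supset A_2\supset\cdots$ and $\db_b\cC^\infty(X)=\Omega_0\subset\Omega_1\subset\cdots$. The assignment $f(0)\mapsto\phi$ induces isomorphisms
\begin{equation}\label{eq:graded}
A_j/A_{j+1}\cong\Omega_j/\Omega_{j-1},\qquad j\geq1 .
\end{equation}
Polynomials in $F$ are annihilated by $\db_\mu$ modulo $t^k$. Hence $\C[Z_0]\subset A_k$, and \eqref{eq:graded} is an isomorphism of $\C[Z_0]$-modules for $j<k$.

We claim that $A_j$ is closed in $\cH$ and contains $\fc$, for $j\leq k$. Suppose this holds for some $j<k$. Then $\Omega_{j-1}$ is a finite dimensional extension of the closed space $\Omega_0$, so it is closed. The polynomials $f(t)$ of degree at most $j$ with $\db_\mu f=O(t^j)$ form a Fr\'echet space mapping onto $A_j$. By the open mapping theorem, $f(0)\mapsto\phi\bmod\Omega_{j-1}$ is continuous. Its kernel $A_{j+1}$ is thus closed, and it contains $\fc$ by Lemma \ref{lem:adapted}(a). This proves the claim.

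It follows that at most $d$ of the modules \eqref{eq:graded} with $j<k$ are nonzero, and that each $a$ annihilates them. Hence $a^d\Omega_{k-1}\subset\Omega_0$. Finally $\varphi(F)=tf$ for a formal series $f$, and $\db_\mu f=t^{k-1}\varphi'(Z_0)\cdot\theta+O(t^k)$. So $\varphi'(Z_0)\cdot\theta\in\Omega_{k-1}$, which gives $Q(\mathsf M\theta)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chart}{\rm(iii)}]
Let $\mathscr Z_0=\{\theta\in\mathscr Z:\cR_1(\theta,\omega\cdot\theta)=0\}$. By \eqref{eq:R1} we have $\mathscr Z_0\cap\ell\sE=\ell p\sE$, so $\mathscr Z_0$ is finite dimensional. Choose $\lambda'$ injective on $\mathscr Z_0$. Suppose that $\psi=t^k\theta+O(t^{k+1})$ along an arc, with $\theta\neq0$. Lemma \ref{lem:obstruction}, applied to $F=U_\mu^{-1}Z$, gives $\theta\in\mathscr Z$. The coefficient of $t^k$ in $\cR_1\Xi=0$ gives $\theta\in\mathscr Z_0$. Hence $\lambda'\psi\not\equiv0$.
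\end{proof}

\subsection{The germs $Y_B$ and an identity principle}
For a finite dimensional subspace $B\subset\sB$, let $Y_B$ be the germ at $0$ of $\{\mu\in\sY:\beta\mu\in B\}$.

To each limit $A$ as in Theorem \ref{thm:compact} we attach a chart as follows. Choose an embedding $Z_0$ adapted to a large ideal in $A$. Choose a finite dimensional $L\subset\cH$ with $Z_0\in L^N$ and $L+A=\cH^s$, and apply Theorem \ref{thm:chart}. Since $L$ is transversal to $A$,
\begin{equation}\label{eq:transversal}
\operatorname{dist}\big(Z_0,(A'\cap L)^N\big)\to0\qquad\text{as }A'\to A .
\end{equation}

\begin{theorem}\label{thm:slices}
For every $j$, the germ $Y_B$ is an analytic subset of a finite dimensional complex submanifold of $\Gamma^j$. Its reduced analytic structure does not depend on $j$.
\end{theorem}
\begin{proof}
For each $A$ consider the finite dimensional analytic set
\[
\widetilde Y_A:=\{(w,Z)\text{ near }(0,Z_0):\ w\in B\oplus p\sE,\ \psi(w,Z)=0\}.
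\]
The map $\mu(w,Z)$ sends it into $\{\mu\in\sY:\beta\mu\in B\}$. We shrink it so that the image is relatively compact in $\sE$, and fix a compact neighborhood $\widetilde K_A\subset\widetilde Y_A$ of $(0,Z_0)$. By \eqref{eq:transversal} and Theorem \ref{thm:chart}(ii), $A$ has a neighborhood $\mathscr V_A$ such that each sufficiently small $\mu\in Y_B$ with $\Ker D(\mu)\in\mathscr V_A$ is in the image of $\widetilde K_A$.

The closed subspaces of codimension at most $q$ form a separable metric space, so countably many $\mathscr V_A$ cover the set of all limits. Finitely many of these contain $\Ker D(\mu)$ for all small $\mu\in\sY$. Otherwise there would be $\mu_k\to0$ with $\Ker D(\mu_k)$ outside the first $k$ of them, contrary to Theorem \ref{thm:compact}.

Let $\widetilde Y$ be the disjoint union of the corresponding sets $\widetilde Y_A$. A compact subset of $\widetilde Y$ maps onto a neighborhood of $0$ in $Y_B$. On the closure of the image of $\widetilde Y$ the topologies of $\sE$ and $\Gamma^j$ agree. So the map is semi-proper over a ball about $0$ in $\Gamma^j$, and (A1) applies. The inclusion $\Gamma^{j+1}\subset\Gamma^j$ is an immersion on finite dimensional submanifolds, which gives the last assertion.
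\end{proof}

\begin{theorem}\label{thm:identity}
Let $r$ be a holomorphic function near $0$ in $\sE\times\cH$ which vanishes on the germ $Y_B\times L'$ for all finite dimensional $B\subset\sB$ and $L'\subset\cH$. Then $r$ vanishes near $0$ on $\sY\times\cH$.
\end{theorem}
\begin{proof}
Suppose that $(\mu_k,f_k)\to0$ in $\sY\times\cH$ and $r(\mu_k,f_k)\neq0$. By Theorem \ref{thm:compact} we may assume that $\Ker D(\mu_k)\to A$, and we use the chart attached to $A$. By \eqref{eq:transversal} and Theorem \ref{thm:chart}(ii), we have $\mu_k=\mu(w_k,Z_k)$ with $(w_k,Z_k)\to(0,Z_0)$ and $\psi(w_k,Z_k)=0$. Thus $r(\mu(w,Z),f)$ does not vanish identically on the germ defined by the finitely many equations $\lambda'\psi(w,Z)=0$.

We apply (A2) in the completion for a suitable norm $\|\cdot\|_j$, with $E_0$ the space of smooth triples $(w,Z-Z_0,f)$. We get an arc in a finite dimensional subspace of $E_0$ along which $\lambda'\psi\equiv0$ and $r\not\equiv0$. By Theorem \ref{thm:chart}(iii), $\psi\equiv0$ along this arc. So it is mapped into some $Y_B\times L'$, a contradiction.
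\end{proof}

\section{The holomorphic extension of CR functions}\label{sec:proof}

\subsection{Formal deformations}
In this section $R$ denotes a reduced complete Noetherian local $\C$-algebra with maximal ideal $\fm$ and residue field $\C$. For a vector space $E$ we put $E_R=\varprojlim(R/\fm^j)\otimes E$. A \emph{formal deformation} over $R$ is an element $\mu\in\sE_R$ which vanishes modulo $\fm$. The operators $U_\mu^{-1}$, $Q_\mu$ and $D(\mu)$ are then defined by Neumann series, whose coefficients are Heisenberg operators. We call $\mu$ \emph{admissible} if $D(\mu)$ has rank at most $q$, that is, if
\[
\det\big((D(\mu)f_i\,|\,\phi_j)\big)_{i,j=0}^q=0\quad\text{in }R
\]
for all $f_i\in\cH$ and all smooth forms $\phi_j$.

\begin{lemma}\label{lem:noether}
Let $\mu$ be admissible over $R$. There are $h=(h_1,\dots,h_l)\in\cH^l$ and a finite dimensional $\cN\subset\cH$ such that for each $f\in\cH_R$ the equation
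$D(\mu)(f-c\cdot h)=0$
has a solution $c\in R^l$. If $f\in\cH\cap\cN^\perp$, every solution has entries in $\fm$.
\end{lemma}
\begin{proof}
For each minimal prime of $R$ choose a minor of $D(\mu)$ of maximal size which does not belong to it. Let $\lambda''$, with values in $\C^{q''}$, consist of the inner products with all the forms occurring in these minors. If $\lambda''D(\mu)f=0$ with $f\in\cH_R$, then bordering the minors shows that each $(D(\mu)f\,|\,\phi)$ lies in all minimal primes. So $D(\mu)f=0$.

Let $\mathsf N\subset R^{q''}$ be the submodule generated by $\lambda''D(\mu)\cH$. It is closed, so it equals $\lambda''D(\mu)\cH_R$. Choose $h$ so that the $\lambda''D(\mu)h_i$ are a minimal system of generators. This proves the first claim.

By the Artin--Rees lemma, $\mathsf N\cap\fm^jR^{q''}\subset\fm\mathsf N$ for some $j$. For $f\in\cH$, the condition $\lambda''D(\mu)f\equiv0\bmod\fm^j$ consists of finitely many equations $(Af\,|\,\phi)=0$, with $A$ a Heisenberg operator and $\phi$ smooth. Let $\cN$ be spanned by the smooth CR functions $\Pi A^*\phi$. The second claim follows from the minimality of the generators.
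\end{proof}

Let $R_B$ be the completed local ring of $Y_B$; it is reduced. The inclusions $Y_B\subset\Gamma^j$ define compatible elements of $(\Gamma^j)_{R_B}$ for all $j$, hence a formal deformation $\mu_B\in\sE_{R_B}$. Its coefficients generate the maximal ideal. It is admissible by Lemma \ref{lem:rank}.

\begin{lemma}\label{lem:represent}
A formal deformation $\mu$ over $R$ is the image of $\mu_B$ under a local homomorphism $R_B\to R$ if and only if it is admissible and $\beta\mu\in B_R$. The homomorphism is unique.
\end{lemma}
\begin{proof}
Only the existence needs proof. It means that the equations of $Y_B$ vanish on $\mu$. An element of $R$ is zero if it is killed by all local homomorphisms to $\C[[t]]$, so we may assume $R=\C[[t]]$. By Lemmas \ref{lem:noether} and \ref{lem:finitecodim}, there are a finite dimensional $L\subset\cH$ and $Z(t)\in L^N[[t]]$ such that $D(\mu(t))Z(t)=0$ and $Z(0)$ is a CR embedding. By Theorem \ref{thm:chart}(ii), $\mu(t)$ is the image of a formal arc in the finite dimensional germ
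$\{(w,Z):w\in B\oplus p\sE,\ \psi(w,Z)=0\}$ at $(0,Z(0))$.
This germ is mapped holomorphically into $Y_B$.
\end{proof}

Let $v$ be a complex contact vector field with coefficients in $\fm$. Then $g=\exp(-L_v)$ acts on functions and vector fields over $R$ and preserves $\C HX$. It carries the graph of a formal deformation $\mu$ to the graph of a formal deformation $g\mu$. The latter is a power series in $(\mu,v)$ whose terms are multilinear differential operators. For $v=v_\rho$ its linear part is $\mu+\cP\rho$.

The identity $g(Wu)=(gW)(gu)$ gives $\db_{g\mu}\,g=g_1\db_\mu$, with an operator $g_1$ on $(0,1)$-forms which is the identity for $v=0$. By \eqref{eq:QD},
\begin{equation}\label{eq:gauge}
D(g\mu)\,G_0=G_1D(\mu),\qquad G_0:=\Pi gU_\mu^{-1},\quad G_1:=Q_{g\mu}g_1 .
\end{equation}
The operators $G_0$ on $\cH_R$ and $G_1$ on $\Ker K$ equal the identity for $v=0$, so they are invertible. In particular $g\mu$ is admissible if and only if $\mu$ is.

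For $\sigma\in\sS$ and $e'\in\sB$, the series $\exp(-L_{v(e')})\sigma$ has linear part $\sigma+e'$. We solve $\beta\exp(-L_{v(e')})\sigma=e$ formally for $e'$. This gives a formally invertible series of continuous polynomials $\Sigma(\sigma,e):=\exp(-L_{v(e')})\sigma$ from $\sS\times\sB$ to $\sE$, with
\[
\beta\Sigma(\sigma,e)=e,\qquad\Sigma(\sigma,0)=\sigma .
\]
Over each $R$, it is a bijection from the pairs of an admissible $\sigma\in\sS_R$ and an $e\in\fm\otimes B$ to the admissible $\mu$ with $\beta\mu\in B_R$. Write $Y_0,R_0,\mu_0$ for the objects attached to $B=0$. By Lemma \ref{lem:represent} we obtain an isomorphism
\begin{equation}\label{eq:product}
R_B\cong R_0[[e]],\qquad\mu_B=\Sigma(\mu_0,e),
\end{equation}
where $e$ now denotes the variable of $B$.

\subsection{A canonical solution and its convergence}
We fix $h\in\cH^l$ and $\cN$ by applying Lemma \ref{lem:noether} to $\mu_0$. We also fix a continuous linear map $\tau:\sE\to\C^m$ which vanishes on $\sB$ and embeds $Y_0$. By \eqref{eq:product}, $(\tau,\beta)$ embeds $Y_B$ in $\C^m\times B$. Put
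\[
\operatorname{Rel}_B:=\big\{c\in\C\{\zeta,e\}^l:\ D(\mu)\big(c(\tau\mu,\beta\mu)\cdot h\big)=0\text{ on }Y_B\big\},\qquad(\zeta,e)\in\C^m\times B .
\]
By Lemma \ref{lem:rank} we may replace $D$ by $\lambda D$ here, so that this is a finite linear system. By the flatness of completion, its formal solutions form the completion of $\operatorname{Rel}_B$.

Choose a standard basis $g_1,\dots,g_r$ of $\operatorname{Rel}_0\subset\C\{\zeta\}^l$, all $\zeta_i$ having weight one. We call a series in $(\zeta,e)$ \emph{normalized} if it contains no multiple of the initial monomials of the $g_j$. By (A3) and Lemma \ref{lem:noether}, the map
\begin{equation}\label{eq:normal}
c(\zeta)\mapsto D(\mu_0)\big(c(\tau\mu_0)\cdot h\big)
\end{equation}
is a bijection from the normalized formal series onto $D(\mu_0)\cH_{R_0}$. Its composition with $\lambda$ is a continuous injective map between products of copies of $\C$. By duality, each coefficient of $c$ is a fixed linear combination of finitely many coefficients of its image in $R_0^q$.

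\begin{lemma}\label{lem:formal}
For each $f\in\cH$ and each $B$ there is exactly one normalized formal series $c(\zeta,e;f)$ such that
\begin{equation}\label{eq:formal}
D(\mu_B)\big(f-c(\tau\mu_B,e;f)\cdot h\big)=0 .
\end{equation}
These series are the restrictions of one series of continuous polynomials on $\C^m\times\sB\times\cH$, which is linear in $f$. Moreover, setting $e=0$ maps $\operatorname{Rel}_B$ onto $\operatorname{Rel}_0$.
\end{lemma}
\begin{proof}
By \eqref{eq:gauge} and \eqref{eq:product}, equation \eqref{eq:formal} is equivalent to
\[
D(\mu_0)\,G_0(\mu_0,e)^{-1}\Big(f-c\big(\tau\Sigma(\mu_0,e),e\big)\cdot h\Big)=0 .
\]
This equation makes sense for $e\in\sB$. Let $c_k$ be the part of $c$ of degree $k$ in $e$. Since $G_0=I$ and $\Sigma=\mu_0$ for $e=0$, the terms of degree $k$ read
\[
D(\mu_0)\big(c_k(\tau\mu_0,e)\cdot h\big)=D(\mu_0)f_k(e).
\]
Here $f_0=f$, and $f_k(e)\in\cH_{R_0}$ is determined by $f$ and $c_0,\dots,c_{k-1}$. By the bijectivity of \eqref{eq:normal} there is exactly one normalized solution $c_k$. Each coefficient of $f_k$ involves only finitely many coefficients of the preceding $c_j$. So, by induction, the coefficients of $c_k$ are continuous polynomials in $(e,f)$, linear in $f$.

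We can also run the recursion with $f=0$, starting from any $c_0\in\operatorname{Rel}_0$. This shows that $\operatorname{Rel}_B\to\operatorname{Rel}_0$ is surjective after completion, hence surjective.
\end{proof}

\begin{theorem}\label{thm:convergence}
The series $c(\zeta,e;f)$ defines a holomorphic function on $\mathscr W\times\cH$, where $\mathscr W$ is a neighborhood of $0$ in $\C^m\times\sB$.
\end{theorem}
\begin{proof}
Fix $f$ and $B$. The finite linear system $\lambda D(\mu)(f-c\cdot h)=0$ on $Y_B$ has a formal solution. By faithful flatness it has a convergent solution $c'\in\C\{\zeta,e\}^l$. By Lemma \ref{lem:rank}, $c'$ solves \eqref{eq:formal}.

Lift the $g_j$ to elements $\widetilde g_j\in\operatorname{Rel}_B$. Give the variables $e$ a weight larger than the degrees of the initial monomials of the $g_j$. Then $\widetilde g_j$ and $g_j$ have the same initial monomial. By (A3), the remainder of $c'$ modulo the $\widetilde g_j$ is a convergent normalized solution of \eqref{eq:formal}. By uniqueness it equals $c$. Thus $c(\cdot,\cdot;f)$ converges near $0$ in $\C^m\times B$, for every $B$ and $f$.

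Let $c^{(d)}$ be the part of $c$ of total degree $d$ on the Fr\'echet space $\C^m\times\sB\times\cH$. We have shown that the closed sets $\{x:|c^{(d)}(x)|\leq j^d\text{ for all }d\}$, $j=1,2,\dots$, cover this space. By the Baire theorem, one of them contains $x_0+\mathscr V$, with $\mathscr V$ a balanced neighborhood of $0$. For $y\in\mathscr V$ the mean value inequality and homogeneity give
\[
|c^{(d)}(y)|\leq\max_{|t|=1}|c^{(d)}(y+tx_0)|=\max_{|t|=1}|c^{(d)}(x_0+ty)|\leq j^d .
\]
So the series converges uniformly on $(2j)^{-1}\mathscr V$. The theorem follows by linearity in $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\mu\in\sE$ near $0$ and $f\in\cH$ we define
\[
S_\mu f:=U_\mu^{-1}\big(f-c(\tau\mu,\beta\mu;f)\cdot h\big).
\]
This map is holomorphic by Theorem \ref{thm:convergence} and Lemma \ref{lem:regular}. By \eqref{eq:formal}, the components of
\[
\lambda\db_\mu S_\mu f=\lambda D(\mu)\big(f-c(\tau\mu,\beta\mu;f)\cdot h\big)
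\]
satisfy the hypothesis of Theorem \ref{thm:identity}. Hence they vanish for $\mu\in\sY$ near $0$ and small $f$, and by linearity for all $f$. Lemma \ref{lem:rank} now gives (i). If $f\in\cH\cap\cN^\perp$, then $c(0,0;f)=0$ by Lemma \ref{lem:noether}, which gives (ii). For (iii), take $F$ from Lemma \ref{lem:finitecodim} and shrink $\mathscr U$ so that $S_\mu F$ is an embedding for all $\mu\in\mathscr U$.
\end{proof}

\section{Applications}

\subsection{Stable embeddings}
\begin{proof}[Proof of Corollary \ref{cor:stable}]
Let a sequence of embeddable structures converge to $T^{1,0}X$. By Gray's theorem there are diffeomorphisms $\gamma_k\to\mathrm{id}$ which pull them back to structures $\mu_k\in\sY$ with $\mu_k\to0$. Let $F$ be a CR embedding with components in $\cH\cap\cN^\perp$. By Theorem \ref{thm:main}, the maps $(S_{\mu_k}F)\circ\gamma_k^{-1}$ are CR for the given structures and converge to $F$. So they are embeddings for large $k$.
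\end{proof}

\subsection{Embedding of smooth families}
\begin{proof}[Proof of Theorem \ref{thm:families}]
All fibers are embeddable, by \cite{Bou75} or by assumption. Fix $t_0\in M$ and let $X$ be its fiber. By the theorems of Ehresmann and Gray, the family near $t_0$ is given by a smooth map $t\mapsto\mu(t)\in\sE$ with values in $\sY$ and $\mu(t_0)=0$. For $f\in\cH\cap\cN^\perp$, the function $(t,x)\mapsto(S_{\mu(t)}f)(x)$ is smooth, is CR on each fiber, and equals $f$ for $t=t_0$. Multiplying by a cut-off function of $t$ proves the second assertion.

Let $F$ be as in Theorem \ref{thm:main}(iii). The complex lines spanned by the secant and tangent vectors of $F(X)$ depend on at most $4n+2$ real parameters. After a generic linear projection, or after adding zero components, we may assume that $F$ takes values in $\C^{2n+2}$. Then $S_{\mu(t)}F$ embeds all fibers near $t_0$ in $\C^{2n+2}$.

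The resulting open cover of $M$ has a refinement consisting of $\dim M+1$ families of pairwise disjoint open sets. So $M$ is covered by open sets $M_0,\dots,M_{\dim M}$ with smooth maps $F_j:\pi^{-1}(M_j)\to\C^{2n+2}$ which are CR embeddings on the fibers. If $(\chi_j)$ is a subordinate partition of unity, the map with components $(\chi_j\circ\pi)F_j$ has the required property.
\end{proof}

\subsection{Stable Kodaira maps}
\begin{proof}[Proof of Theorem \ref{thm:kodaira}]
The space $\cH\cap\cN^\perp$ is defined in $\cH$ by integration against finitely many smooth densities. For the given volume form it is therefore the orthogonal complement in $\cH$ of a finite dimensional space $\cN'\subset\cH$. The orthogonal projection $\Pi'$ onto $\cN'$ is smoothing and commutes with $\Pi$. Put
\[
\widetilde P:=(I-\Pi')P(I-\Pi').
\]
This operator is formally self-adjoint and differs from $P$ by a smoothing operator of finite rank. By \cite[Theorem 1.4]{HHMS}, $G_k^{\widetilde P}$ is a CR embedding for large $k$. Since $T_{\widetilde P}=(\Pi-\Pi')P(\Pi-\Pi')$, its eigenfunctions with nonzero eigenvalue belong to $\cH\cap\cN^\perp$. The assertions follow from Corollary \ref{cor:stable} and Theorem \ref{thm:main}.
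\end{proof}

\begin{thebibliography}{99}
\bibitem{Aka81} T.~Akahori, \emph{The new estimate for the subbundles $E_j$ and its application to the deformation of the boundaries of strongly pseudoconvex domains}, Invent. Math. 63 (1981), 311--334.
\bibitem{AGL02} T.~Akahori, P.~M.~Garfield and J.~M.~Lee, \emph{Deformation theory of 5-dimensional CR structures and the Rumin complex}, Michigan Math. J. 50 (2002), 517--549.
\bibitem{BM23} D.~Barlet and J.~Magn\'usson, \emph{Cycles of finite type}, preprint, 2023.
\bibitem{BG88} R.~Beals and P.~Greiner, \emph{Calculus on Heisenberg manifolds}, Ann. of Math. Studies 119, Princeton, 1988.
\bibitem{BiM87} E.~Bierstone and P.~D.~Milman, \emph{Relations among analytic functions I, II}, Ann. Inst. Fourier 37 (1987).
\bibitem{BlE96} J.~Bland and C.~L.~Epstein, \emph{Embeddable CR-structures and deformations of pseudoconvex surfaces I: Formal deformations}, J. Algebraic Geom. 5 (1996), 277--368.
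\bibitem{Bou75} L.~Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy--Riemann induites formelles}, S\'eminaire Goulaouic--Lions--Schwartz 1974--1975, Exp. 9.
\bibitem{BE90} D.~M.~Burns and C.~L.~Epstein, \emph{Embeddability for three-dimensional CR-manifolds}, J. Amer. Math. Soc. 3 (1990), 809--841.
\bibitem{CL92} D.~Catlin and L.~Lempert, \emph{A note on the instability of embeddings of Cauchy--Riemann manifolds}, J. Geom. Anal. 2 (1992), 99--104.
\bibitem{CCY12} S.~Chanillo, H.-L.~Chiu and P.~Yang, \emph{Embeddability for 3-dimensional Cauchy--Riemann manifolds and CR Yamabe invariants}, Duke Math. J. 161 (2012), 2909--2921.
\bibitem{Eps98} C.~L.~Epstein, \emph{A relative index on the space of embeddable CR-structures I, II}, Ann. of Math. 147 (1998), 1--59, 61--91.
\bibitem{Eps12} C.~L.~Epstein, \emph{Subelliptic $\mathrm{Spin}_{\mathbb C}$ Dirac operators IV: Proof of the relative index conjecture}, arXiv:1203.5456.
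\bibitem{EH00} C.~L.~Epstein and G.~M.~Henkin, \emph{Stability of embeddings for pseudoconcave surfaces and their boundaries}, Acta Math. 185 (2000), 161--237.
\bibitem{FS74} G.~B.~Folland and E.~M.~Stein, \emph{Estimates for the $\overline\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. 27 (1974), 429--522.
\bibitem{Gra72} H.~Grauert, \emph{\"Uber die Deformation isolierter Singularit\"aten analytischer Mengen}, Invent. Math. 15 (1972), 171--198.
\bibitem{HL75} F.~R.~Harvey and H.~B.~Lawson, \emph{On boundaries of complex analytic varieties I}, Ann. of Math. 102 (1975), 223--290.
\bibitem{HHMS} H.~Herrmann, C.-Y.~Hsiao, G.~Marinescu and W.-C.~Shen, \emph{Semi-classical spectral asymptotics of Toeplitz operators on CR manifolds}, arXiv:2303.17319.
\bibitem{HLM18} C.-Y.~Hsiao, X.~Li and G.~Marinescu, \emph{On the stability of equivariant embedding of compact CR manifolds with circle action}, Math. Z. 289 (2018); arXiv:1608.00893.
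\bibitem{HLY06} X.~Huang, H.-S.~Luk and S.~S.-T.~Yau, \emph{On a CR family of compact strongly pseudoconvex CR manifolds}, J. Differential Geom. 72 (2006), 353--379.
\bibitem{Koh86} J.~J.~Kohn, \emph{The range of the tangential Cauchy--Riemann operator}, Duke Math. J. 53 (1986), 525--545.
\bibitem{Kur77} M.~Kuranishi, \emph{Application of $\overline\partial_b$ to deformation of isolated singularities}, Proc. Sympos. Pure Math. 30, Part 1 (1977), 97--106.
\bibitem{Lem92} L.~Lempert, \emph{On three-dimensional Cauchy--Riemann manifolds}, J. Amer. Math. Soc. 5 (1992), 923--969.
\bibitem{Lem94} L.~Lempert, \emph{Embeddings of three dimensional Cauchy--Riemann manifolds}, Math. Ann. 300 (1994), 1--15.
\bibitem{LS19} X.~Li and G.~Su, \emph{On a holomorphic family of Stein manifolds with strongly pseudoconvex boundaries}, arXiv:1902.07365.
\bibitem{Lin73} H.-S.~Ling, \emph{Extending families of pseudoconcave spaces}, Math. Ann. 204 (1973), 13--48.
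\bibitem{Mat00} D.~Mathieu, \emph{Universal reparametrization of a family of cycles: a new approach to meromorphic equivalence relations}, Ann. Inst. Fourier 50 (2000), 1155--1189.
\bibitem{Miy99} K.~Miyajima, \emph{CR construction of the flat deformations of normal isolated singularities}, J. Algebraic Geom. 8 (1999), 403--470.
\bibitem{Ohs84} T.~Ohsawa, \emph{Global realization of strongly pseudoconvex CR manifolds}, Publ. Res. Inst. Math. Sci. 20 (1984), 599--605.
\bibitem{Pon08} R.~Ponge, \emph{Heisenberg calculus and spectral theory of hypoelliptic operators on Heisenberg manifolds}, Mem. Amer. Math. Soc. 194 (2008), no. 906.
\bibitem{Ram70} J.-P.~Ramis, \emph{Sous-ensembles analytiques d'une vari\'et\'e banachique complexe}, Ergeb. Math. Grenzgeb. 53, Springer, 1970.
\bibitem{Tak20} Y.~Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for embeddable CR manifolds}, Duke Math. J. 169 (2020), 3417--3438.
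\bibitem{Tan75} N.~Tanaka, \emph{A differential geometric study on strongly pseudo-convex manifolds}, Kinokuniya, Tokyo, 1975.
\end{thebibliography}
\end{document}
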